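\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bU}{\mathbf U}
\newcommand{\UU}{\mathbb U}
\newcommand{\rad}{\mathbf{rad}}

\begin{document}
\title{Fisher--Hartwig Asymptotics for Random Unitary Pencils and Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotics of the joint moments, of all nonnegative real orders, of the characteristic polynomial of an arbitrary matrix $*$-polynomial in independent Haar unitaries, at all points off an algebraic curve. Inside the limiting spectrum the answer has Fisher--Hartwig form, with universal Barnes $G$-factors and a constant given by finite determinants. This settles a problem raised by Jury and Roman, and gives a central limit theorem for the log-determinant.
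\end{abstract}

\maketitle

\section{Introduction}

Let $U_1,\dots,U_g$ be independent Haar distributed elements of $U(d)$. For a tuple $\mathcal X$ of $k\times k$ matrices, Jury and Roman \cite{JR} studied the {\it random unitary pencil} $L_{\mathcal X}(\cU)=I+\sum_jX_j\otimes U_j$. They conjectured that
\begin{equation}\label{eqn:JR}
\lim_{d\to\infty}\E\,\det L_{\mathcal X}(\cU)\,\overline{\det L_{\mathcal X'}(\cU)}=\det\Big(I-\sum_{j}X_j\otimes\overline{X'_j}\Big)^{-1}
\end{equation}
when both tuples have outer spectral radius less than $1$, and proved this for triangular coefficients. The full conjecture has since been proved by Jury, van Rensburg and Roman \cite{JvRR}.

Formula (\ref{eqn:JR}) is a multivariable strong Szeg\H{o} theorem. Its hypothesis makes the pencil invertible in the limit, where the $U_j$ become the generators $u_j$ of the reduced $C^*$-algebra of the free group. For one unitary, the loss of invertibility leads to {\it Fisher--Hartwig asymptotics}, such as the formula \cite{KS}
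\[
\E|\det(I+U)|^{2\gamma}\sim\frac{G(1+\gamma)^2}{G(1+2\gamma)}\,d^{\gamma^2},
\]
where $G$ is the Barnes function. The paper \cite{JR} ends with the corresponding problem for several unitaries: to find the asymptotics of the moments of $|\det(z-\sum x_jU_j)|$ when $z$ lies inside the support of the Brown measure. We solve this problem, and we do so for arbitrary polynomials, real exponents, and several points at once. Put
\[
\mathsf F_d(\gamma)=\frac{(2\pi)^{\gamma/2}}{G(1+\gamma)}\,d^{\gamma^2/2}.
\]

\begin{thm}\label{thm:poly}
Let $P$ be any square matrix of noncommutative polynomials in the $U_j$ and $U_j^*$. There is a real algebraic curve $\mathcal C_P\subset\C$ with the following property. For $z_1,\dots,z_r\notin\mathcal C_P$ there are numbers $\Delta_a>0$, a real quadratic form $\mathfrak q$, and a finite matrix $(n_{al})$ of nonnegative integers such that
\begin{equation}\label{eqn:poly}
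\E\prod_{a=1}^r|\det(z_a-P(\cU))|^{2\gamma_a}\sim e^{\mathfrak q(\gamma)}\prod_{a}\Delta_a^{2\gamma_ad}\ \prod_l\mathsf F_d\Big(\sum_an_{al}\gamma_a\Big)
\end{equation}
as $d\to\infty$, locally uniformly for $\gamma\in[0,\infty)^r$. The $a^{th}$ row of $(n_{al})$ is nonzero exactly when $z_a$ is in the spectrum of $P(u)$.
\end{thm}

All the constants come from finite matrices. After linearization, $z_a-P$ splits into irreducible pencils. We show that each of these has an {\it outer} or a {\it balanced} normal form (Theorem~\ref{thm:normal}), and the $n_{al}$ are the multiplicities of the balanced factors. The constant $e^{\mathfrak q}$ is given by the determinant in (\ref{eqn:JR}), evaluated on the normal forms, with its vanishing eigenvalues removed and renormalized (Theorem~\ref{thm:main}). The number $\Delta_a$ is the Fuglede--Kadison determinant of $z_a-P(u)$.

For example, let $P=\sum X_j\otimes U_j$, where the $X_j$ have no common nontrivial invariant subspace. Then there is just one factor. So for $z$ in the spectrum, excluding finitely many values of $|z|$, the moment is asymptotic to $\Delta^{2\gamma d}\cK^{-\gamma^2/2}\mathsf F_d(\gamma)$ for some $\Delta,\cK>0$. For scalar coefficients everything is elementary. The conic case $2|x_j|^2>\sum_i|x_i|^2$ was treated in \cite{JR}, and the opposite case is as follows.

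\begin{cor}\label{cor:scalar}
Let $x_0,\dots,x_g$ be nonzero, with $2|x_j|^2<\sum_i|x_i|^2$ for all $j$. There are $\mathsf u>0$ and $p_j\in(0,1)$ with $\sum p_j=1$ and $p_j(1-p_j)=\mathsf u|x_j|^2$, and for $\gamma\ge0$
\[
\E|\det(x_0I+x_1U_1+\dots+x_gU_g)|^{2\gamma}\sim\Big(\mathsf u^{-1}\prod_j(1-p_j)\Big)^{\gamma d}\,\cK^{-\gamma^2/2}\,\mathsf F_d(\gamma),
\]
where $\cK=\prod_j(1-p_j)^{-2}\cdot\sum_jp_j(1-p_j)\prod_{i\ne j}(1-2p_i)$.
\end{cor}

\begin{cor}\label{cor:sum}
Let $g\ge2$, let $z_1,\dots,z_r$ be distinct with $0<|z_a|<\sqrt g$, and let $\gamma_a\geq0$. Then
\begin{multline*}
\E\prod_a|\det(z_a-U_1-\dots-U_g)|^{2\gamma_a}\sim\prod_a\Delta(z_a)^{2\gamma_ad}\,(\pi\varrho(z_a))^{\gamma_a^2/2}\,\mathsf F_d(\gamma_a)\\
\times\prod_{a<b}|z_a-z_b|^{-2\gamma_a\gamma_b}\prod_{a,b}\mathsf h(z_a,z_b)^{-\gamma_a\gamma_b/2},
\end{multline*}
where $\varrho(z)=g^2(g-1)/(\pi(g^2-|z|^2)^2)$ is the density of the Brown measure \cite{HL}, and
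\[
\Delta(z)^2=g\Big(\frac{g(g-1)}{g^2-|z|^2}\Big)^{g-1},\qquad
\mathsf h(z,z')=\frac1g\Big(1-\frac{(g-|z|^2)(g-|z'|^2)}{g^2(g-1)^2}\Big)^{g-1}.
\]
\end{cor}

\begin{cor}\label{cor:clt}
In the setting of Theorem~\ref{thm:poly}, the variables
\[
\big(\log|\det(z_a-P(\cU))|-d\log\Delta_a\big)\big/\sqrt{\tfrac14\log d}
\]
converge jointly in law to a centered Gaussian vector with covariance $\sum_ln_{al}n_{bl}$.
\end{cor}

\subsection{Discussion and overview of the proofs}

The factor $\mathsf F_d$ was found for the Ginibre ensemble by Webb and Wong \cite{WW}. Bourgade, Dubach, Hartung and Keles \cite{BDHK} proved the multi-point formula for random normal matrices, and Cipolloni and Landon \cite{CL} have treated matrices with i.i.d.\ entries. For models built from Haar unitaries there are exact formulas for some integer moments \cite{FK,JR}, and universality of the least singular value of a sum of two rotated matrices \cite{CheL}. A general $P(\cU)$ has neither independent entries nor a known eigenvalue density, so we work directly on $U(d)^g$.

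The first step is algebraic. We write $|\det L|^2$, up to a constant, as a determinant whose logarithm involves only reduced words. This is in the spirit of the non-backtracking operators of Bordenave and Collins \cite{BC}. The balanced form is a unitary analog of Gurvits's operator scaling \cite{Gu}, which Mai and Speicher \cite{MS} connected with determinants of semicircular pencils.

The second step regularizes the determinant at a scale $\eta$, and follows its moments down to $\eta\asymp1/d$. We use loop equations under a tilted measure, as in Johansson \cite{Jo}, together with moment bounds of the kind proved by Bourgade, Mody and Pain \cite{BMP}.

The third step removes the regularization. We prove an equidistribution estimate for eigenvectors (compare \cite{CES}) and deduce loop equations at the microscopic scale. This route to universality is due to Bourgade and Huang \cite{BH}, and was used for self-adjoint polynomials in Wigner matrices by Guionnet, Huang and Wang \cite{GHW}. We need a uniqueness theorem for several hard edges at once, in the presence of the tilt, and we obtain it from a maximum principle.

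\subsection{Reader's guide}
Section~\ref{sec:background} collects known results. Section~\ref{sec:normal} constructs the normal forms. The main asymptotic formula is stated as Theorem~\ref{thm:main} and proved in Sections~\ref{sec:meso} and~\ref{sec:micro}, with one lemma postponed to Section~\ref{sec:hard}. Section~\ref{sec:poly} deduces the results stated above. Section~\ref{sec:remarks} identifies $\Delta_a$ and describes the cases we do not cover.

\section{Background}\label{sec:background}

\subsection{Haar unitaries}
It is convenient to add one more independent Haar unitary $U_0$. The $U_0^*U_j$ are again independent and Haar, so nothing is lost. We write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms, and $|\cdot|$ for the Hilbert--Schmidt norm of a matrix whose size does not depend on $d$. Such a matrix $Q$ is identified with $Q\otimes I_d$. An event holds {\it with overwhelming probability} (w.o.p.) if its complement has Haar measure $O(d^{-n})$ for every $n$.

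We use the following facts. Here $\tau$ is the canonical trace and $S$ is a self-adjoint matrix polynomial.
\begin{itemize}
\item[(a)] \cite{MM} Haar measure has log-Sobolev constant $O(1/d)$. Hence $\operatorname{Var}\Phi\le Cd^{-1}\E|\nabla\Phi|^2$, and $|\nabla\Phi|\le\ell$ implies $\PP(|\Phi-\E\Phi|>x)\le2e^{-cdx^2/\ell^2}$.
\item[(b)] By \cite{CM} and (a), the spectrum of $S(\cU)$ lies w.o.p.\ in any fixed neighborhood of that of $S(u)$.
\item[(c)] \cite{Pa} For smooth $f$, we have $\E\Tr f(S(\cU))=d\,(\Tr\otimes\tau)f(S(u))+o(1)$.
\item[(d)] \cite{MSS} The traces of nonempty cyclically reduced words in $\cU$ converge jointly to centered complex Gaussians. The limit of $\E\Tr U^w\,\overline{\Tr U^{w'}}$ is the number of cyclic rotations taking $w$ to $w'$.
\item[(e)] \cite{Ha} If $x$ is a linear combination of reduced words of length $n$ in the $u_j^{\pm1}$, then $\|x\|\le(n+1)\tau(x^*x)^{1/2}$.
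\end{itemize}

\subsection{Reduced tuples}
A tuple $\cY=(Y_{ij})$ of square matrices, indexed by $0\le i\ne j\le g$, is {\it reduced} if $Y_{ij}Y_{jl}=0$ always. Put
\[
Y(\cU)=\sum Y_{ij}\otimes U_i^*U_j,\qquad D_\cY=\det(I+Y(\cU)).
\]
For two tuples let $T(\cY,\cY')$ be the map $Z\mapsto\sum Y_{ij}ZY_{ij}'^*$, and put
\[
\cK(\cY,\cY')=\det(I-T(\cY,\cY'))=\det\Big(I-\sum Y_{ij}\otimes\overline{Y'_{ij}}\Big).
\]
As in \cite{JR}, $\rad(\cY)^2$ is the spectral radius of $T(\cY,\cY)$, and the spectral radius of $T(\cY,\cY')$ is at most $\rad(\cY)\rad(\cY')$. The tuple $Y^\dagger_{ij}=Y_{ji}^*$ is reduced, and $D_{\cY^\dagger}=\overline{D_\cY}$. Call $\cY$ {\it symmetric} if every word has the same trace in $\cY$ as in $\cY^\dagger$. The next lemma is a variant of the results of \cite{JvRR}.

\begin{lem}\label{lem:szego}
Let $\cY_l$ be finitely many symmetric reduced tuples with $\rad(\cY_l)<1$. Then $I+Y_l(u)$ is invertible. There are smooth functions $\phi_l\ge\log|D_{\cY_l}|$, with equality w.o.p., such that $|\nabla\phi_l|\le C\sqrt d$, the $\phi_l$ converge in law, and
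\[
\E\exp\Big(\sum\gamma_l\phi_l\Big)\to\prod_{l,l'}\cK(\cY_l,\cY_{l'})^{-\gamma_l\gamma_{l'}/2}
\]
locally uniformly in real $\gamma$.
\end{lem}

\begin{proof}
Drop the index $l$. The power $Y(u)^n$ involves only reduced words of length $2n$, so by (e) the spectral radius of $Y(u)$ is at most $\rad(\cY)$. All these powers are traceless. Hence $S=(I+Y)^*(I+Y)$ satisfies $(\Tr\otimes\tau)\log S(u)=0$ \cite[Lemma 4.3]{HL}. Choose a smooth $f\ge\log$ on $[0,\infty)$ which equals $\log$ near the spectrum of $S(u)$, and put $\phi=\frac12\Tr f(S(\cU))$. The gradient bound is clear, and $\phi=\log|D_\cY|$ w.o.p.\ by (b).

Consider $\phi+\operatorname{Re}\sum_{n\le n_0}\frac1n\Tr(-Y(\cU))^n$. Its mean tends to $0$ by (c). Its gradient is at most $C\|f'(S)(I+Y)^*-\sum_{n<n_0}(-Y)^n\|_2$. By (a) and asymptotic freeness, its variance is therefore at most $C\|\sum_{n\ge n_0}(-Y(u))^n\|^2+o(1)$. Now let $n_0\to\infty$. By (d) and symmetry, the $\phi_l$ converge jointly to centered Gaussians with covariances
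\[
\sum_n\tfrac1n\Tr T(\cY_l,\cY_{l'})^n=-\log\cK(\cY_l,\cY_{l'}).
\]
Exponential moments converge by (a).
\end{proof}

The following is standard in the theory of matrix product states (compare \cite{FNW}).

\begin{lem}\label{lem:schur}
If $\rad(\cY),\rad(\cY')\le1$ and $\cK(\cY,\cY')=0$, then $\cY$ and $\cY'$ have a nonzero irreducible composition factor in common, up to similarity.
\end{lem}

\begin{proof}
By triangularizing, we may assume that both tuples are irreducible. Then the Perron--Frobenius eigenvectors of the associated completely positive maps are positive definite. After similarities we thus have $\sum Y_{ij}Y_{ij}^*\le I$ and $\sum Y_{ij}'^*Y_{ij}'\le I$. If $0\neq Z=\sum Y_{ij}ZY_{ij}'^*$, then $|Z|^2\le\sum|ZY_{ij}'^*|^2\le|Z|^2$. Equality forces $ZY_{ij}'^*=Y_{ij}^*Z$, so $Z^*$ is a nonzero intertwiner.
\end{proof}

\subsection{The Bessel gap probability}
Let $\gamma\ge0$. Give $(0,\infty)^d$ the Laguerre law, with density proportional to $\prod_{a<b}(\lambda_a-\lambda_b)^2\prod_a\lambda_a^\gamma e^{-\lambda_a/d}$. Then $\PP(\min\lambda_a>s/4)$ converges to the Fredholm determinant $\mathsf E_\gamma(s)>0$ of the Bessel kernel on $(0,s)$ \cite{Fo}. Deift, Krasovsky and Vasilevska \cite{DKV} proved that
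\begin{equation}\label{eqn:DKV}
\mathsf E_\gamma(s)\sim\frac{G(1+\gamma)}{(2\pi)^{\gamma/2}}\,s^{-\gamma^2/4}e^{-s/4+\gamma\sqrt s}\qquad(s\to\infty).
\end{equation}

\section{Normal forms for pencils}\label{sec:normal}

From now on a {\it pencil} is $L=\sum_{j=0}^gX_j\otimes U_j$, with $k\times k$ coefficients. It is {\it equivalent} to $aLb$ for $a,b\in GL_k$. A nonzero pencil is {\it irreducible} if $\dim\sum_jX_jW>\dim W$ for every subspace $0\ne W\ne\C^k$. In that case the ranges of the $X_j$ span $\C^k$. Every pencil is equivalent to a block triangular one whose diagonal blocks are irreducible or zero.

\subsection{Outer and balanced pencils}
Given orthogonal projections $e_0,\dots,e_g$ with sum $I$, some possibly zero, put $\bU=\sum e_j\otimes U_j$ and $\cD(Z)=\sum e_jZe_j$. We call $Z$ {\it block diagonal} if $\cD(Z)=Z$.

We call $L$ {\it outer} if there are such projections on $\C^k$ with $e_jX_j=X_je_j=e_j$, and the reduced tuple $Y^\circ_{ij}=e_iX_j$ has $\rad(\cY^\circ)\le1$. It is {\it strictly outer} if $\rad(\cY^\circ)<1$. The pencils in (\ref{eqn:JR}) are the strictly outer ones with $e_0=I$. For outer $L$ we have $L=\bU(I+Y^\circ(\cU))$, and we set $\Delta=1$ and $\cY=\cY^\circ\oplus\cY^{\circ\dagger}$.

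Next let the $e_j$ act on a finite dimensional space $V=\bigoplus V_j$. Let $\alpha,\beta:\C^k\to V$ be contractions with
\[
\cD(\alpha\alpha^*)=\cD(\beta\beta^*)=p,\qquad0<p<1.
\]
Put $\sigma=\sqrt{p(1-p)}$, $h=p\sigma^{-1}$, $A=\alpha\alpha^*-p$, $B=\beta\beta^*-p$, and
\begin{equation}\label{eqn:balanced}
L=\alpha^*h^{-1}\bU\beta,\qquad Y_{ij}=e_i\sigma^{-1}Ae_j\sigma^{-1}B,\qquad\Delta^2=\det(1-p).
\end{equation}
We call $L$ {\it balanced} if it has this form with $\alpha,\beta$ isometries. The tuple $\cY$ is reduced since $\cD(A)=\cD(B)=0$, and symmetric by cyclicity of the trace. Also
\begin{equation}\label{eqn:rows}
\cD(A^2)=\cD((\alpha\alpha^*)^2)-p^2\le\sigma^2,\qquad\cD(B^2)\le\sigma^2.
\end{equation}
These are equalities for isometries and strict for strict contractions. So $\sum Y_{ij}Y_{ij}^*$ equals $I$ in the first case, and is less than $I$ in the second.

\begin{lem}\label{lem:det}
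In the setting of (\ref{eqn:balanced}),
\[
\det\begin{pmatrix}1-\alpha^*\alpha&-L\\L^*&1-\beta^*\beta\end{pmatrix}=\Delta^{2d}D_\cY .
\]
In particular $|\det L|^2=\Delta^{2d}D_\cY$ for balanced pencils, as for outer ones.
\end{lem}

\begin{proof}
Put $\UU=\left(\begin{smallmatrix}0&-\bU\\\bU^*&0\end{smallmatrix}\right)$ and $\omega=\alpha\oplus\beta$. Then $\UU^2=-1$, so $N=p+\sigma\UU$ has inverse $1-h^{-1}\UU$ and determinant $\det(p)^d$. The matrix in the lemma is $1-\omega^*N^{-1}\omega$, whose determinant is $\det(N-\omega\omega^*)/\det N$. Finally $N-\omega\omega^*=\sigma\UU\,(1+\UU\sigma^{-1}(A\oplus B))$ has determinant $\det(\sigma^2)^d\det(1+\bU^*\sigma^{-1}A\bU\sigma^{-1}B)$.
\end{proof}

\begin{thm}\label{thm:normal}
Every irreducible pencil is equivalent to an outer pencil or to a balanced pencil.
\end{thm}

We need a form of the fact that stable orbits are closed \cite{Ki}.

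\begin{lem}\label{lem:coercive}
Let $L$ be irreducible. Suppose that the $a_nX_jb_n$ are bounded and $|\det a_nb_n|\ge c>0$. Then there are scalars $\lambda_n>0$ such that $\lambda_na_n$ and $\lambda_n^{-1}b_n$ stay in a compact subset of $GL_k$.
\end{lem}

\begin{proof}
By irreducibility and compactness, $\max_j\|\pi X_j\pi'\|$ is bounded below over nonzero projections with $\operatorname{rank}\pi+\operatorname{rank}\pi'\ge k$. So the decreasing singular values satisfy $s_i(a_n)s_l(b_n)\le C$ for $i+l\ge k$. The determinant bound then gives $s_i(a_n)s_{k+1-i}(b_n)\asymp1$ for all $i$. Hence $s_i(a_n)/s_{i+1}(a_n)\asymp s_i(a_n)s_{k-i}(b_n)\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Factor $X_j=a_j^*b_j$ with $a_j,b_j:\C^k\to V_j$ surjective. For $0<\eta\le1$, Brouwer's theorem gives positive semidefinite solutions of
\[
h_j'=a_j\Big(\eta+\sum_{i\ne j}a_i^*h_ia_i\Big)^{-1}a_j^*,\qquad h_j=b_j\Big(\eta+\sum_{i\ne j}b_i^*h_i'b_i\Big)^{-1}b_j^*,
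\]
and these are automatically invertible. We may replace $(a_j,b_j,h_j,h_j')$ by $((\mathsf m^*)^{-1}a_j,\mathsf mb_j,\mathsf mh_j\mathsf m^*,(\mathsf m^*)^{-1}h_j'\mathsf m^{-1})$ for any invertible $\mathsf m$. So we may assume that $h_j=h_j'$ is diagonal. Put
\[
S=\eta+\sum a_i^*h_ia_i,\qquad S'=\eta+\sum b_i^*h_ib_i,
\]
\[
\alpha=(h_j^{1/2}a_jS^{-1/2})_j,\qquad\beta=(h_j^{1/2}b_jS'^{-1/2})_j .
\]
The Woodbury formula gives $a_jS^{-1}a_j^*=b_jS'^{-1}b_j^*=(h_j+h_j^{-1})^{-1}$. We are therefore in the setting of (\ref{eqn:balanced}), with $h=\bigoplus h_j$ and $p=h^2(1+h^2)^{-1}$, and
\[
\alpha^*h^{-1}\bU\beta=S^{-1/2}LS'^{-1/2},\qquad1-\alpha^*\alpha=\eta S^{-1},\qquad1-\beta^*\beta=\eta S'^{-1}.
\]
By Lemma~\ref{lem:det}, $\det(L^*L+\eta^2)=(\det S\det S'\det(1-p))^dD_\cY$. Here $\rad(\cY)<1$, so $\log D_\cY$ is tight as $d\to\infty$ by Lemma~\ref{lem:szego}. It follows that, uniformly in $\eta$,
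\begin{equation}\label{eqn:capacity}
\det S\,\det S'\,\det(1-p)\le C.
\end{equation}

The matrices $\hat A=\sigma^{-1}A$ and $\hat B=\sigma^{-1}B$ are bounded by (\ref{eqn:rows}). So is $h^{-1}\beta$, because $\cD(h^{-1}\beta\beta^*h^{-1})=1-p$. Let $\eta\to0$ along a sequence on which these matrices and $\alpha,\beta,p$ converge. Let $\pi$ and $\pi_0$ project onto the coordinates where $p\to1$ and $p\to0$, respectively.

Suppose first that $\pi=0$. By (\ref{eqn:capacity}) and Lemma~\ref{lem:coercive}, $S\asymp\lambda I$ and $S'\asymp\lambda^{-1}I$ for scalars $\lambda$. Since $\eta\Tr S^{-1}=k-\Tr p=\eta\Tr S'^{-1}$, we have $\lambda\asymp1$. So the limits of $\alpha,\beta$ are isometries, and the limit pencil is equivalent to $L$. Its $j^{th}$ coefficient has rank $\dim V_j$, which forces $e_j\alpha$ to map onto $V_j$. Thus $p>0$ in the limit, and the limit pencil is balanced.

Now suppose $\pi\ne0$. In the limit $\pi A=\pi B=0$, so $\pi\alpha$ and $\pi\beta$ become coisometries onto $\pi V$. Choose rows $\nu$ completing the limit of $\pi\alpha$ to a unitary, and multiply $S^{-1/2}LS'^{-1/2}$ on the left by $\binom{\sigma^{-1}\pi\alpha}{\nu}$. The modulus of the determinant of this matrix is comparable to $\det(1-p)^{-1/2}$. The resulting pencil has block rows
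\[
\pi\bU\beta+\pi\hat A\bU h^{-1}\beta\qquad\text{and}\qquad\nu\alpha^*\bU h^{-1}\beta .
\]
By (\ref{eqn:capacity}) and Lemma~\ref{lem:coercive}, its limit $L'$ is equivalent to $L$. In the limit $\sigma\hat B\pi=B\pi=0$, so $h^{-1}\beta\beta^*\pi=\sigma\pi+(1-p)\hat B\pi$ tends to $\pi_0\hat B\pi$. Also $\alpha^*\pi_0\to0$. Hence
\[
L'\beta^*\pi=\begin{pmatrix}\pi\bU+\pi\hat A\bU\pi_0\hat B\pi\\0\end{pmatrix}.
\]
Irreducibility forces $\operatorname{rank}\pi=k$. So $L$ is equivalent to the upper block. This is outer with respect to the $\pi e_j$, since $\cD(\hat A)=\cD(\hat B)=0$ and $\cD(\hat A\hat A^*),\cD(\hat B\hat B^*)\le I$.
\end{proof}

\subsection{The eigenvalue $1$}
Let $L,L'$ be balanced, with primes marking the data of $L'$. Then $T(\cY,\cY')=\Psi_A\Psi_B$, where
\[
\Psi_A(Z)=\sigma^{-1}\cD(AZA')\sigma'^{-1},\qquad\Psi_B(Z)=\sigma^{-1}\cD(BZB')\sigma'^{-1}.
\]
If $L=L'$, both maps fix $I$. Call $L$ {\it simple} if $1$ is an algebraically simple eigenvalue of $T(\cY,\cY)$.

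\begin{lem}\label{lem:modes}
\emph{(i)} If $L,L'$ are simple and $\cK(\cY,\cY')=0$, then $D_\cY=D_{\cY'}$.

\emph{(ii)} If $L$ is irreducible and balanced but not simple, then $\dim V=2k$ and $\det L=\zeta_d\det\bU\;\overline{\det L}$, where $\zeta_d\ne0$ is independent of $\cU$.
\end{lem}

\begin{proof}
Each $e_j\sigma^{-1}A$ is a coisometry onto $V_j$. So $|\Psi_A(Z)\sigma'|\le|ZA'|=|Z\sigma'|$ for block diagonal $Z$, and likewise for $B$. In particular the eigenvalue $1$ has no Jordan blocks.

Identify its eigenspace with the space $\mathcal F$ of pairs satisfying $Z_1=\Psi_AZ_2$ and $Z_2=\Psi_BZ_1$. For such a pair equality holds in the bounds above. With $\Lambda Z=\sigma^{-1}Z\sigma'$, this means
\[
Z_2A'=A\,\Lambda Z_1,\qquad Z_1B'=B\,\Lambda Z_2 .
\]
Multiply on the right by $A'$ and $B'$ respectively, and apply $\cD$. This shows that $(\Lambda Z_2,\Lambda Z_1)\in\mathcal F$. As $\Lambda$ is positive definite, $\mathcal F$ has a basis of pairs $(Z,\pm Z)$ with $Z$ an eigenvector of $\Lambda$. For each such $Z$ there is a real $\mu\neq0$ with
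\begin{equation}\label{eqn:intertwine}
ZA'=\mu AZ,\qquad ZB'=\mu BZ,\qquad Z\sigma'=|\mu|\sigma Z .
\end{equation}
Note that $Z^*Z$ commutes with $A',B'$, and $ZZ^*$ commutes with $A,B$.

(i) A block diagonal matrix commuting with $A,B$ also commutes with $\sigma^2=\cD(A^2)$. It is then fixed by $T(\cY,\cY)$, so it is scalar. The same holds for $L'$. Thus $Z$ in (\ref{eqn:intertwine}) is a multiple of a unitary, and $ZY'_{ij}=Y_{ij}Z$.

(ii) Put $q=2p-1$, and consider the reflections $2A+q=2\alpha\alpha^*-1$ and $2B+q=2\beta\beta^*-1$. A block diagonal projection $\pi$ commuting with both splits off a square summand of $L$ of size $\Tr\pi p$. So the block diagonal commutant of $A,B,q$ consists of scalars. Write $\{\cdot,\cdot\}$ for the anticommutator. We have $4A^2+2\{A,q\}+q^2=1$ and $q^2=1-4\cD(A^2)$. Hence a block diagonal $Z$ commuting with $A^2$ commutes with $q^2$ and $\{A,q\}$. The same holds for $B$.

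We claim that some nonzero block diagonal matrix anticommutes with $A$ and $B$. Suppose not. If a block diagonal $Z$ commutes with $A,B$, then $[Z,q]$ anticommutes with them, so $[Z,q]=0$ and $Z$ is scalar. Each $Z$ in (\ref{eqn:intertwine}) is therefore a multiple of a unitary, which gives $|\mu|=1$. Then $\mu=1$ and $Z$ is scalar, so $L$ is simple. This proves the claim.

Let $Z$ be such a matrix, chosen self-adjoint. Then $\{Z,q\}$ commutes with $A,B,q$, so it is a real scalar $2y$. For either reflection $R$ we get $\{Z,R\}=2y$. So $Z^2$ commutes with both, and we may normalize $Z^2=1$. Then $|y|\le\|q\|<1$, and
\[
(Z-y)(1+R)=(1-R)(Z+y).
\]
Thus the invertible matrix $Z-y$ maps $\ran\alpha$ and $\ran\beta$ onto their orthogonal complements, and $\dim V=2k$. Applying $\cD$ gives $(Z-y)p=(1-p)(Z+y)$, whence $(Z-y)h(Z-y)=(1-y^2)h^{-1}$. By Jacobi's complementary minor identity for $h^{-1}\bU$, $\det L$ is a nonzero constant times
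\[
\det\bU\cdot\det\big(\beta^*(Z-y)h\bU^*(Z-y)\alpha\big)=\det\bU\cdot\det((1-y^2)L^*).\qedhere
\]
\end{proof}

\section{Moments of regularized determinants}\label{sec:meso}

We can now state the main formula. Here $\det'$ is the product of the nonzero eigenvalues.

\begin{thm}\label{thm:main}
Let $L_1,\dots,L_m$ be simple balanced pencils with $\cK(\cY_l,\cY_{l'})\ne0$ for $l\ne l'$, and let $L_{m+1},\dots,L_{m'}$ be strictly outer. Put $\cK_{ll'}=\cK(\cY_l,\cY_{l'})$, except that
\[
\cK_{ll}=\frac{\det'(I-T(\cY_l,\cY_l))}{\Tr\sigma_l^2}\qquad\text{for }l\le m .
\]
Then, locally uniformly for $\gamma\in[0,\infty)^{m'}$,
\[
\E\prod_{l}|\det L_l|^{2\gamma_l}\sim\prod_l\Delta_l^{2\gamma_ld}\ \prod_{l,l'}\cK_{ll'}^{-\gamma_l\gamma_{l'}/2}\ \prod_{l\le m}\mathsf F_d(\gamma_l).
\]
\end{thm}

To obtain the uniformity, we allow $\gamma$ to depend on $d$ and converge. Constants $C,c$ may depend on the pencils and on a bound for $\gamma$.

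\subsection{The regularization}
Let $V,p,A,B,e_j$ be the direct sums of the data of $L_1,\dots,L_m$, and let $v_l$ be the dimension of the $l^{th}$ summand of $V$. We work on $\mathcal V=V\oplus V$, with $\UU$ as in Lemma~\ref{lem:det}. Put
\[
J=1\oplus(-1),\qquad q=(2p-1)\oplus(2p-1),\qquad H=2A\oplus2B,\qquad R=H+q .
\]
Then $R$ is a reflection commuting with $J$. Let $\Pi_l$ project onto the two copies of the $l^{th}$ summand, and put $J_l=J\Pi_l$ and $R_l=R\Pi_l$. Since $\Tr J_lq=0$, the $J_l$ and $R_l$ are mutually orthogonal. Their squared norms are $2v_l$.

The projections $e_j\oplus0$ and $0\oplus e_j$ will be called {\it ports}. On $\mathcal V$ we write $\cD(Z)=\sum_eeZe$, summed over the ports.

For $0\le t\le1$ put
\[
\eta=1-t,\qquad s_t=\sqrt{1-t^2q^2},\qquad N_t=tq+s_t\UU,\qquad M_t=N_t-tR=s_t\UU-tH .
\]
Since $N_t$ is unitary, $\Gamma=\Gamma_t=M_t^{-1}$ exists for $t<1$, and $\|\Gamma\|\le1/\eta$. Also $\Gamma^*=J\Gamma J$.

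Let $D_{l,t}$ be the determinant of $s_t^{-1}M_t$ on the range of $\Pi_l$. For $t<1$ it is real and nonzero, hence positive. As in Lemma~\ref{lem:det}, $D_{l,t}=D_{\cY_l(t)}$, where $\cY_l(t)$ is defined by (\ref{eqn:balanced}) with $2ts_t^{-1}$ in place of $\sigma^{-1}$. Since $s_t\geq s_1=2\sigma$, we have $\cY_l(1)=\cY_l$ and $\rad(\cY_l(t))\le t^2$. Using the functions of Lemma~\ref{lem:szego} for the outer pencils, put
\[
\phi=\sum_{l>m}\gamma_l\phi_l,\qquad w_t=e^\phi\prod_{l\le m}D_{l,t}^{\gamma_l},\qquad\cZ_t=\E w_t .
\]
Let $\PP_t$ and $\E_t$ refer to the probability measure with density $w_t/\cZ_t$.

Let $\tr$ be the normalized partial trace over $\C^d$. For $Q\in\operatorname{End}\mathcal V$ put
\[
\theta=\theta_t=\tr\Gamma,\qquad\Theta_Q=\tr(\Gamma Q\Gamma).
\]
Write $(Z_1\oplus Z_2)^\flat=Z_2\oplus Z_1$, and define $\cS_tZ=s_t\,\cD(Z)^\flat s_t+t^2\cD(HZH)$.

\begin{lem}\label{lem:identities}
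For $t<1$ and bounded $Q$,
\begin{gather}
(1-t^2)\,\Gamma J\Gamma=J+tJR\,\Gamma+t\,\Gamma JR,\qquad\|\Gamma\|_2^2\le Cd(1+|\theta|)/\eta,\label{eqn:ward}\\
\cS_t\theta=0,\qquad\Tr J_l\theta=0,\label{eqn:one}\\
\cS_t\Theta_Q=O(1+|\theta|),\qquad(1-t^2)\Tr J_l\Theta_Q=\Tr J_lQ+O(|\theta|).\label{eqn:two}
\end{gather}
Moreover $\cS_1J_l=\cS_1R_l=0$. Uniformly for $t\in[0,1]$ and $Z\in\operatorname{End}\mathcal V$,
\begin{gather}
|Z|\le C\Big(\sum_e|[e,Z]|+|\cS_tZ|+\sum_l|\Tr J_lZ|\Big),\label{eqn:stab}\\
\dist(Z,\operatorname{span}\{J_l\})\le C\Big(\sum_e|[e,Z]|+|\cS_1Z|\Big).\label{eqn:stab2}
\end{gather}
\end{lem}

\begin{proof}
From $N_t\Gamma=1+tR\Gamma$ we get $(1-t^2)\Gamma^*\Gamma=1+tR\Gamma+t\Gamma^*R$. This gives (\ref{eqn:ward}) and the second part of (\ref{eqn:two}).

The matrices $\rho=JN_t^*$ and $\rho'=RJ$ are reflections, traceless on each summand, and $J\Gamma=\sum_nt^n\rho(\rho'\rho)^n$. Each $\rho(\rho'\rho)^n$ is conjugate to $\rho$ or $\rho'$. So $\Tr J_l\theta=0$.

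Next we have
\begin{align*}
s_t\UU\,\Gamma\,\UU s_t&=\UU s_t+tH+t^2H\Gamma H,\\
s_t\UU\,\Gamma Q\Gamma\,\UU s_t&=(1+tH\Gamma)Q(1+t\Gamma H).
\end{align*}
Apply $\cD\circ\tr$, and use $\cD(\tr\UU X\UU)=-\cD(\tr X)^\flat$. This gives the rest of (\ref{eqn:one}) and (\ref{eqn:two}). The identities $\cD(H^2)=s_1^2$ and $HRH=R-2q+qRq$ give $\cS_1J_l=\cS_1R_l=0$.

Finally, suppose that $Z=Z_1\oplus Z_2$ commutes with the ports and $\cS_tZ=0$. Then $Z_2$ determines $Z_1$, and $Z_2$ is fixed by $T(\cY(t),\cY(t))$, where $\cY(t)=\bigoplus_{l\le m}\cY_l(t)$. If $t<1$, this forces $Z=0$. If $t=1$, the hypotheses of Theorem~\ref{thm:main} force $Z\in\operatorname{span}\{J_l\}$. The two inequalities follow by compactness.
\end{proof}

\subsection{Integration by parts}
Fix a port $e$. For $E\in M_d$ there is a complexified invariant vector field $\partial_E$ with $\partial_E\UU=[e\otimes E,\UU]$. It acts by $\partial_EU_j=EU_j$ if $e=e_j\oplus0$, and by $\partial_EU_j=-U_jE$ if $e=0\oplus e_j$. With $F=[e,R]$ we have $\partial_EM_t=[e\otimes E,M_t]+tF\otimes E$. Hence
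\begin{equation}\label{eqn:derivative}
\partial_E\Gamma=[e\otimes E,\Gamma]-t\,\Gamma(F\otimes E)\Gamma,\qquad\partial_E\log D_{l,t}=t\Tr\big(\Pi_l\Gamma(F\otimes E)\big).
\end{equation}
Let $E_{ab}$ be the matrix units of $M_d$. For a smooth function $X=\sum X_{ab}\otimes E_{ab}$ and a smooth scalar function $\Phi$, put
\[
\dv X=d^{-2}\sum_{a,b}\partial_{E_{ab}}X_{ab},\qquad\partial_X\Phi=\sum_{a,b}X_{ab}\,\partial_{E_{ab}}\Phi .
\]
Invariance of Haar measure and the Cauchy--Schwarz inequality give
\begin{equation}\label{eqn:ibp}
\E[\Phi\dv X]=-d^{-2}\,\E\,\partial_X\Phi,\qquad|\partial_X\Phi|\le C\|X\|_2|\nabla\Phi| .
\end{equation}
Since $\sum_{a,b}(XE_{ab}X')_{ab}=d^2\tr X\tr X'$, we find
\begin{align}
\dv\Gamma&=[e,\theta]-t\theta F\theta,\label{eqn:div1}\\
\dv(\Gamma Q\Gamma)&=[e,\Theta_Q]-\theta[e,Q]\theta-t\theta F\Theta_Q-t\Theta_QF\theta .\label{eqn:div2}
\end{align}
Differentiating the inverse, and using $\|\Gamma\|_2\ge c\sqrt d$ for the term $\phi$, we also have
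\begin{equation}\label{eqn:grad}
|\nabla\theta|\le\frac{C\|\Gamma\|_2}{d\eta},\qquad|\nabla\Theta_Q|\le\frac{C\|\Gamma Q\Gamma\|_2}{d\eta},\qquad|\nabla\log w_t|\le C\|\Gamma_t\|_2 .
\end{equation}

\subsection{From the macroscopic scale to the scale $1/d$}

\begin{prop}\label{prop:local}
There is $\kappa_0$ such that, whenever $d\eta\ge\kappa_0$,
\[
\PP_t\big(d\eta|\theta_t|>x\big)\le Ce^{-cx^2}\qquad(x\ge0).
\]
\end{prop}

\begin{proof}
Let $t'\le t$ and $\eta'=1-t'$. Put $\chi=(1+|\theta_{t'}|^2)^{-1}$, and let $\rho$ be an entry of $\chi\dv\Gamma_{t'}$ for some port. By (\ref{eqn:div1}), $\rho$ is a bounded function of $\theta_{t'}$ with bounded derivative. The resolvent identity gives
\begin{equation}\label{eqn:compare}
\|\Gamma_t\|_2\le C(\eta'/\eta)\|\Gamma_{t'}\|_2 .
\end{equation}
Apply (\ref{eqn:ibp}) with $X=\Gamma_{t'}$ and $\Phi=w_t\chi\bar\rho|\rho|^{2n-2}$. Since $\chi\|\Gamma_{t'}\|_2^2\le Cd/\eta'$, the bounds (\ref{eqn:grad}) and (\ref{eqn:compare}) give
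\[
\E_t|\rho|^{2n}\le\frac{Cn}{(d\eta')^2}\E_t|\rho|^{2n-2}+\frac C{d\eta}\E_t|\rho|^{2n-1},
\]
with $C$ independent of $n$. So the $L^{2n}(\PP_t)$ norm of $\rho$ is at most $C\sqrt n/(d\eta')+C/(d\eta)$. If $r_{t'}$ is the maximum of $|\rho|$ over entries and ports, it follows that
\begin{equation}\label{eqn:residual}
\PP_t\Big(r_{t'}>\frac C{d\eta}+\frac x{d\eta'}\Big)\le Ce^{-cx^2}.
\end{equation}

By (\ref{eqn:one}), (\ref{eqn:stab}) and (\ref{eqn:div1}), there are $\epsilon,C_1>0$ such that $|\theta_{t'}|\le2\epsilon$ implies $|\theta_{t'}|\le C_1r_{t'}$. At $t'=0$ this conclusion always holds, since $\theta_0$ is bounded and (\ref{eqn:div1}) is linear. Also $|\partial_{t'}\theta_{t'}|\le C(1+|\theta_{t'}|)/\eta'$ by (\ref{eqn:ward}). Consider the grid $\eta_j=\max\{(1-\delta)^j,\eta\}$. If the constant $\delta$ is small, then $|\theta|\le\epsilon$ at one grid point implies $|\theta|\le2\epsilon$ at the next.

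Let $\eta_*=1-t_*$ be the largest grid point at which $r>\epsilon/C_1$, and put $\eta_*=0$ if there is none. If $\kappa_0$ is large, (\ref{eqn:residual}) and a union bound give $\PP_t(d\eta_*>x)\le Ce^{-cx^2}$. If $\eta_*=0$, induction along the grid gives $|\theta_t|\le C_1r_t$. Otherwise the same induction gives $|\theta_{t_*}|\le C$, and then
\[
|\theta_t-\theta_{t_*}|\le Cd^{-1}\eta_*\|\Gamma_t\|_2\|\Gamma_{t_*}\|_2\le C\eta_*/\eta .
\]
In either case $d\eta|\theta_t|\le C(d\eta\,r_t+d\eta_*)$.
\end{proof}

\begin{prop}\label{prop:growth}
For $d\eta\ge\kappa_0$,
\[
\partial_t\log\cZ_t=\frac1{2\eta}\sum_{l\le m}\gamma_l^2+O\Big(\eta^{-1/2}+\frac1{d\eta^2}\Big).
\]
\end{prop}

\begin{proof}
Apply (\ref{eqn:ibp}) with $\Phi=w_t$ and $X=\Gamma Q\Gamma$. We have $|\Theta_Q|\le C(1+|\theta|)/\eta$. So (\ref{eqn:div2}), (\ref{eqn:grad}) and Proposition~\ref{prop:local} give $[e,\E_t\Theta_Q]=O(1/(d\eta^2))$. Together with (\ref{eqn:two}), (\ref{eqn:stab}) and $\cS_tJ_l=O(\eta)$, this yields
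\begin{equation}\label{eqn:Theta}
\E_t\Theta_Q=\sum_l\frac{\Tr J_lQ}{4v_l\eta}J_l+O\Big(1+\frac1{d\eta^2}\Big).
\end{equation}
Let $\epsilon_{\mu\nu}$ be matrix units for $\mathcal V$. By (\ref{eqn:derivative}),
\begin{equation}\label{eqn:tilt}
\partial_\Gamma\log D_{l,t}=t\sum_{a,b}\Gamma_{ab}\Tr(\Pi_lF\,\Gamma_{ba})=td\sum_{\mu,\nu}\Theta_{\epsilon_{\mu\nu}\Pi_lF}\,\epsilon_{\nu\mu}.
\end{equation}
The main term of (\ref{eqn:Theta}) contributes $td\,J_lFJ_l/(4v_l\eta)$ to this, and $J_lFJ_l=[e,R_l]$. Also $\E_t|\partial_\Gamma\phi|\le Cd\eta^{-1/2}$ and $\E_t|\theta|^2\le C(d\eta)^{-2}$. Thus (\ref{eqn:ibp}) with $X=\Gamma$ shows that
\[
Z=d\,\E_t\theta+\sum_{l\le m}\frac{\gamma_l}{4v_l\eta}R_l
\]
satisfies $[e,Z]=O(\eta^{-1/2}+1/(d\eta^2))$. Moreover $\cS_tZ=O(1)$ and $\Tr J_lZ=0$. By (\ref{eqn:stab}), $Z$ obeys the same bound as $[e,Z]$.

Finally, $\partial_t(ts_t^{-1})=s_t^{-3}$ gives $\partial_t\log D_{l,t}=-d\Tr(\Pi_ls_t^{-2}H\theta)$. Since $\cD(HR)=s_1^2$, we have $\Tr(s_t^{-2}HR_l)=2v_l+O(\eta)$, and the result follows.
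\end{proof}

\begin{cor}\label{cor:meso}
For fixed $\kappa\ge\kappa_0$, as $d\to\infty$,
\[
\cZ_{1-\kappa/d}=e^{O(1/\kappa)+o(1)}\prod_{l\le m}\Big(\frac d{\kappa v_l}\Big)^{\gamma_l^2/2}\prod_{l,l'}\cK_{ll'}^{-\gamma_l\gamma_{l'}/2}.
\]
\end{cor}

\begin{proof}
Consider the $l^{th}$ summand. On block diagonal matrices, $\Psi_A$ and $\Psi_B$ both fix $I$ and preserve the functional $\Tr(\sigma^2\,\cdot)$. Their analogs for $\cY_l(t)$ send $I$ to $t^2s_1^2s_t^{-2}=I-\frac\eta2\sigma^{-2}+O(\eta^2)$. So the simple eigenvalue $1$ moves to $1-\eta v_l/\Tr\sigma_l^2+O(\eta^2)$. Hence $\cK(\cY_l(t),\cY_l(t))\sim\eta v_l\cK_{ll}$ as $\eta\to0$.

Now apply Lemma~\ref{lem:szego} at a fixed $\eta_1>0$, integrate Proposition~\ref{prop:growth} from $\eta_1$ to $\kappa/d$, and let $\eta_1\to0$ after $d\to\infty$.
\end{proof}

Enlarge $\kappa_0$ so that the corollary also applies to $2\gamma$. Then the density of $\PP_{1-\kappa/d}$ has $L^2$ norm at most $d^C$. Consequently, {\it an event which holds w.o.p.\ has $\PP_{1-\kappa/d}$-probability tending to $1$.}

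\section{Removing the regularization}\label{sec:micro}

\subsection{Equidistribution}
Call $Q\in\operatorname{End}\mathcal V$ {\it centered} if it is orthogonal to all the $J_l$ and $R_l$. A {\it microscopic resolvent} is a matrix $(N_t-xR)^{-1}$ with $x\le t\le1$ and $d(1-x)$ in a fixed compact subset of $(0,\infty)$. Its norm is $O(d)$.

\begin{prop}\label{prop:que}
There is $c>0$ such that, w.o.p., all microscopic resolvents $\Gamma',\Gamma''$ and all centered $Q$ with $|Q|\le1$ satisfy
\[
\|\Gamma'Q\Gamma''\|_1\le d^{2-c},\qquad|\Tr Q\Gamma'|\le d^{1-c}.
\]
\end{prop}

\begin{proof}
We first work with $\Gamma=\Gamma_t$ at $\eta=d^{-3/4}$. Let $Q$ run over an orthonormal basis of the centered matrices, and put
\[
\mathcal E=\eta^4\sum_Q\|\Gamma Q\Gamma\|_2^2,\qquad r=d\eta^2\Big(\sum_{Q,e}|\dv(\Gamma Q\Gamma)|^2\Big)^{1/2}.
\]
Proposition~\ref{prop:local} with $\gamma=0$ gives $|\theta|\le d^{-3/16}$ w.o.p. On this event $|\Theta_Q|\le C/\eta$, so $r\le Cd^{1/4}$ and $\cS_1\Theta_Q=O(1)$. Insert (\ref{eqn:two}) and (\ref{eqn:div2}) first into (\ref{eqn:stab}) and then into (\ref{eqn:stab2}). This gives
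\begin{equation}\label{eqn:que1}
d\eta^2|\Theta_Q|\le C(r+d^{1/16}),\qquad d\eta^2\dist(\Theta_Q,\operatorname{span}\{J_l\})\le C(r+d^{-1/8}).
\end{equation}

Now $\|\Gamma Q\Gamma\|_2^2=\Tr[(\Gamma J\Gamma)Q(\Gamma J\Gamma)JQ^*J]$. Expand both factors $\Gamma J\Gamma$ by (\ref{eqn:ward}). The centered matrices are stable under adjoints, conjugation by $J$, and multiplication by $JR$ on either side. So the terms with two factors $\Gamma$ are bounded multiples of $d\eta^{-2}\Tr(\Theta_{Q'}Q'')$ with $Q',Q''$ centered. The other terms are $O(d\eta^{-2})$. Hence
\[
\mathcal E\le C(r+d^{-1/8}).
\]
Using (\ref{eqn:grad}), (\ref{eqn:que1}) and $r\le Cd^{1/4}$, we also get
\[
|\nabla\dv(\Gamma Q\Gamma)|\le\frac C{d\eta^3}\Big(\mathcal E^{1/2}+d^{-1/8}(r+d^{1/16})\Big)\le\frac C{d\eta^3}(r+d^{-1/8})^{1/2}.
\]
Apply (\ref{eqn:ibp}) to each entry of $\dv(\Gamma Q\Gamma)$, taking for $\Phi$ the conjugate of that entry times $r^{2n-2}$. All quantities are polynomially bounded in $d$, so for every $n'$
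\[
\E r^{2n}\le C_nd^{-1/4}\,\E\big[r^{2n-2}(r+d^{-1/8})\big]+O(d^{-n'}).
\]
Thus $\|r\|_{L^{2n}}\le C_nd^{-3/16}$ for all $n$, and so $\mathcal E\le Cd^{-1/8}$ w.o.p.

Put $\epsilon=1/100$, and let $\Gamma_\circ$ be $\Gamma_t$ at $1-t=d^{\epsilon-1}$. By Proposition~\ref{prop:local}, w.o.p.\ $|\tr\Gamma_\circ|\le d^{-\epsilon/2}$ and $\|\Gamma_\circ\|_2\le Cd$. Let each of $\Gamma',\Gamma''$ be either microscopic or equal to $\Gamma_\circ$. Comparison with $\Gamma_\circ$ gives $\|\Gamma'\|_2,\|\Gamma''\|_2\le Cd^{1+\epsilon}$. Also $\Gamma'-\Gamma=\Gamma'\,O(\eta)\,\Gamma$ and $\Gamma''-\Gamma=\Gamma\,O(\eta)\,\Gamma''$, where $O(\eta)$ refers to the operator norm. Since $\|\Gamma\|_2\le Cd^{7/8}$,
\[
\|\Gamma'Q\Gamma''\|_1\le Cd^{2+2\epsilon}\mathcal E^{1/2}+Cd^{1+\epsilon}\|\Gamma\|_2\le Cd^{2+2\epsilon-1/16}.
\]
Finally $|\Tr Q(\Gamma'-\Gamma_\circ)|\le Cd^{\epsilon-1}\|\Gamma_\circ Q\Gamma'\|_1$, which gives the second bound.
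\end{proof}

\subsection{The microscopic loop equations}
Work on the $l^{th}$ summand, and put $n=v_ld$. The unitary $\mathcal O=N_1R$ has size $2n$ and determinant $1$, and $JR$ conjugates it to $\mathcal O^*$. So its eigenvalues can be listed as $e^{\pm i\varphi_a}$, $1\le a\le n$. Put $\lambda_a=n^2\sin^2(\varphi_a/2)$, and relate $y\ge0$ to $x\in(0,1]$ by $y=n^2(1-x)^2/(4x)$. Since $\det N_1=1$,
\[
\xi_l(y):=x^{-n}\det\big(s_1^{-1}(N_1-xR)\big)=\text{const}\cdot\prod_a(\lambda_a+y),
\]
where the constant is positive and independent of $y$ and $\cU$. Note that $\xi_l(0)=D_{\cY_l}$. Define
\begin{equation}\label{eqn:W}
W_l(y)=\frac{\xi_l'(y)}{\xi_l(y)},\qquad W_l(y,y')=\frac{yW_l(y)-y'W_l(y')}{y-y'}=\sum_a\frac{\lambda_a}{(\lambda_a+y)(\lambda_a+y')} .
\end{equation}

Fix $\kappa\ge\kappa_0$; constants in this subsection may depend on $\kappa$. Put $x_*=1-\kappa/d$, and let $y_{l,d}$ correspond to $x_*$. Then $y_{l,d}\to y_l^*:=(\kappa v_l/2)^2$. Put $\tilde w=e^\phi\prod_{l\le m}\xi_l(y_{l,d})^{\gamma_l}$, and let $\tilde\PP$, $\tilde\E$ refer to the corresponding probability measure. By the resolvent identity and (\ref{eqn:ward}), every microscopic resolvent satisfies
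\begin{equation}\label{eqn:dominate}
|\tr\Gamma'|+d^{-2}\|\Gamma'\|_2^2\le C(1+|\theta_{x_*}|).
\end{equation}

\begin{lem}\label{lem:switch}
We have $\E\tilde w\sim\cZ_{x_*}\prod_{l\le m}e^{\gamma_l\kappa v_l}$. Under $\tilde\PP$ all moments of $|\theta_{x_*}|$ are bounded, and events holding w.o.p.\ have probability tending to $1$.
\end{lem}

\begin{proof}
Differentiating $\log\det(s_t^{-1}(N_t-x_*R))$ in $t$ gives
\[
\log\frac{\xi_l(y_{l,d})}{D_{l,x_*}}=-n\log x_*+\int_{x_*}^1\Tr\big(Q_t(N_t-x_*R)^{-1}\big)\,dt,
\]
where
\[
Q_t=\Pi_l\big(q+tq^2s_t^{-2}(tq-x_*R)\big)=\Pi_l(q-q^2s_1^{-2}H)+O(1/d).
\]
The leading term is centered, because $\cD(H)=0$ and $\cD(HR)=s_1^2$. By Proposition~\ref{prop:que}, the logarithm tends to $\kappa v_l$ in $\PP_{x_*}$-probability. By (\ref{eqn:dominate}) it is $O(1+|\theta_{x_*}|)$. Proposition~\ref{prop:local} then shows that $\tilde w/w_{x_*}$ is bounded in every $L^p(\PP_{x_*})$, and all the claims follow.
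\end{proof}

Call $\Phi$ a {\it test function} if it is a finite product of factors $(\xi_{l'}(y')/\xi_{l'}(y''))^{c}$ with fixed $0<y'\le y''$ and $c\ge0$. Then $0<\Phi\le1$. We write it as $\Phi=\prod_r\xi_{l_r}(y_r)^{c_r}$.

\begin{prop}\label{prop:loop}
Under $\tilde\PP$ each $W_l(y)$, $y>0$, has bounded moments. For every test function $\Phi$,
\begin{equation}\label{eqn:loop}
\tilde\E\Big[\Phi\cdot\Big(yW_l(y)^2-1+\gamma_lW_l(y,y_l^*)+\sum_{r:\,l_r=l}c_rW_l(y,y_r)\Big)\Big]\to0 .
\end{equation}
\end{prop}

\begin{proof}
Let $x$ correspond to $y$, and put $\Gamma'=\Pi_l(N_1-xR)^{-1}$. Then $\Omega=R\Gamma'$ equals $(\mathcal O-x)^{-1}$ on the $l^{th}$ summand. Differentiating the definition of $\xi_l$ gives
\[
\vartheta:=\frac{\Tr\Omega}{2n}=\frac{1+O(1/d)}2\sqrt y\,W_l(y)-\frac1{2x}.
\]
So the moment bounds follow from (\ref{eqn:dominate}) and Lemma~\ref{lem:switch}. Below, $\approx$ means that the difference tends to $0$ in $\tilde\PP$-probability. By (\ref{eqn:dominate}) it then tends to $0$ in $L^1(\tilde\PP)$ as well.

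Choose a port with $F_l=[e,R_l]\ne0$. The matrix $F_l$ is skew-adjoint, commutes with $J$, and anticommutes with $R$. The identities $\Tr J_l\Gamma'=0$, (\ref{eqn:derivative}) and (\ref{eqn:div1}) hold for $\Gamma'$ by the same proofs, with $x$ in place of $t$. Proposition~\ref{prop:que} therefore gives $\tr\Gamma'\approx\vartheta R_l$, and
\begin{equation}\label{eqn:loop1}
\Tr(F_l\dv\Gamma')\approx(\vartheta+\vartheta^2)\Tr F_l^2\approx\tfrac14\big(yW_l(y)^2-1\big)\Tr F_l^2 .
\end{equation}

Let $x',\Gamma'',\Omega'$ be associated in the same way with $(l',y')$, and put $F_{l'}=[e,R_{l'}]$. As in (\ref{eqn:tilt}),
\[
d^{-2}\Tr\big(F_l\,\partial_{\Gamma'}\log\xi_{l'}(y')\big)=x'd^{-2}\sum_{\mu,\nu}\Tr\big(\Gamma'\,\epsilon_{\mu\nu}F_{l'}\,\Gamma''\,\epsilon_{\nu\mu}F_l\big).
\]
By Proposition~\ref{prop:que}, we may replace $\epsilon_{\mu\nu}F_{l'}$ and $\epsilon_{\nu\mu}F_l$ by their projections onto the orthogonal complement of the centered matrices. If $l'\ne l$, the result is $0$. If $l'=l$, it is
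\[
\frac{x'}{4n^2}\sum_{Z,Z'\in\{J_l,R_l\}}\Tr(F_lZF_lZ')\Tr(\Gamma'Z\Gamma''Z')=\frac{x'\Tr F_l^2}{4n^2}\Tr\big(\Omega(\Omega'^*-\Omega')\big).
\]
Here the mixed terms vanish because $F_l$ anticommutes with $JR$. Pairing conjugate eigenvalues of $\mathcal O$, we compute
\[
\Tr\big(\Omega(\Omega'^*-\Omega')\big)=\frac{n^2}{xx'}\sum_a\frac{\lambda_a(1-\lambda_a/n^2)}{(\lambda_a+y)(\lambda_a+y')} .
\]
Therefore
\begin{equation}\label{eqn:loop2}
d^{-2}\Tr\big(F_l\,\partial_{\Gamma'}\log\xi_{l'}(y')\big)\approx\tfrac14\delta_{ll'}W_l(y,y')\Tr F_l^2 .
\end{equation}
Also $d^{-2}\partial_{\Gamma'}\phi\approx0$. Apply (\ref{eqn:ibp}) to $X=\Gamma'$ and the function $\tilde w\Phi$, and insert (\ref{eqn:loop1}) and (\ref{eqn:loop2}). Dividing by $\frac14\Tr F_l^2\ne0$ gives (\ref{eqn:loop}).
\end{proof}

These equations determine the limit.

\begin{lem}\label{lem:hard}
Fix $\gamma_l\ge0$ and $y_l^*>0$. For each $d$, let $\xi_1,\dots,\xi_m$ be random polynomials with positive leading coefficients and all zeros in $(-\infty,0]$. Define $W_l$ by (\ref{eqn:W}), and suppose that the conclusions of Proposition~\ref{prop:loop} hold. Then the ratios $\xi_l(0)/\xi_l(y_l^*)$ converge jointly in law to strictly positive variables, and
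\[
\tilde\E\prod_l\Big(\frac{\xi_l(0)}{\xi_l(y_l^*)}\Big)^{\gamma_l}\to\prod_l\frac{e^{-y_l^*}}{\mathsf E_{\gamma_l}(4y_l^*)} .
\]
\end{lem}

The proof is given in Section~\ref{sec:hard}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $m=0$, use Lemma~\ref{lem:szego}. In general,
\[
\E\prod_lD_{\cY_l}^{\gamma_l}=\E\tilde w\cdot\tilde\E\Big[\Big(e^{-\phi}\prod_{l>m}D_{\cY_l}^{\gamma_l}\Big)\prod_{l\le m}\Big(\frac{\xi_l(0)}{\xi_l(y_{l,d})}\Big)^{\gamma_l}\Big].
\]
The first factor in the brackets lies in $[0,1]$ and equals $1$ w.o.p., so it may be dropped. Combine Corollary~\ref{cor:meso} with Lemmas~\ref{lem:switch} and~\ref{lem:hard}, the last applied with the limiting value of $\gamma$. Writing $\mathsf s_l=(\kappa v_l)^2$, we obtain
\[
\frac{\E\prod_lD_{\cY_l}^{\gamma_l}}{\prod_{l\le m}d^{\gamma_l^2/2}\prod_{l,l'}\cK_{ll'}^{-\gamma_l\gamma_{l'}/2}}=e^{O(1/\kappa)+o(1)}\prod_{l\le m}\frac{\mathsf s_l^{-\gamma_l^2/4}e^{-\mathsf s_l/4+\gamma_l\sqrt{\mathsf s_l}}}{\mathsf E_{\gamma_l}(\mathsf s_l)} .
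\]
The left side does not depend on $\kappa$. Let $d\to\infty$ and then $\kappa\to\infty$, and apply (\ref{eqn:DKV}) and Lemma~\ref{lem:det}.
\end{proof}

\section{Hard edge lemma}\label{sec:hard}

We prove Lemma~\ref{lem:hard} in three steps. We pass to a limit, show that the limit is unique, and then evaluate it in one example.

\subsection*{Passing to the limit}
On compact subsets of $\C\setminus(-\infty,0]$ we have $|W_l|\le CW_l(1)$. So the $W_l$ are tight as random holomorphic functions. Take a subsequential limit, and keep the notation $W_l$. Put $I_l(y)=\int_0^yW_l$; before the limit, this equals $\log(\xi_l(y)/\xi_l(0))$.

Test functions are bounded continuous functionals of the $W_l$, and $0\le W_l(y,y')\le W_l(y)$. So (\ref{eqn:loop}) becomes an exact identity in the limit. Taking $\Phi=1$ gives $\tilde\E\,yW_l(y)^2\le1$. Since $yW_l(y)$ is increasing, it follows that almost surely $I_l(y)<\infty$, and $yW_l(y)\to0$ as $y\to0$.

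Before the limit, if $\epsilon W_l(\epsilon)<1/2$ then $\xi_l$ has no zero in $[-\epsilon,0]$, and $I_l(\epsilon)\le2\epsilon W_l(\epsilon)$. Hence the $I_l(y)$ converge in law together with the $W_l$.

\subsection*{Uniqueness}
Let $\mathbb Q$ be the limit law reweighted by $\exp(-\sum\gamma_lI_l(y_l^*))$ and normalized. For labels $l_1,\dots,l_n$ define
\[
\psi(y_1,\dots,y_n)=\E_{\mathbb Q}\exp\Big(-\sum_rI_{l_r}(y_r)\Big).
\]
This function is bounded and continuous on $[0,\infty)^n$, smooth in the interior, and symmetric in variables with the same label. These functions are the joint moments of the bounded variables $e^{-I_l(y)}$. So they determine $\mathbb Q$, and hence the limit law.

In (\ref{eqn:loop}) take $(l,y)=(l_1,y_1)$ and
\[
\Phi=\prod_{l'}\Big(\frac{\xi_{l'}(\epsilon)}{\xi_{l'}(y_{l'}^*)}\Big)^{\gamma_{l'}}\prod_r\frac{\xi_{l_r}(\epsilon)}{\xi_{l_r}(y_r)},
\]
and let $\epsilon\to0$ in the limiting identity. We have $W_l(y,\epsilon)\to W_l(y)$, and
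\[
W_l(y)-W_l(y,y')=y'\,\frac{W_l(y')-W_l(y)}{y-y'} .
\]
Dominated convergence therefore gives $\mathcal L\psi=0$, where
\[
\mathcal L=y_1\partial_1^2-\gamma_{l_1}\partial_1-1+\sum_{r\ne1,\ l_r=l_1}\frac{y_r}{y_1-y_r}(\partial_1-\partial_r).
\]
Where $y_r=y_1$, the corresponding term extends continuously as $\frac12y_r(\partial_1-\partial_r)^2$, by symmetry.

Let $\psi,\tilde\psi$ come from two limit laws, possibly of different sequences satisfying the hypotheses. We show that $\psi=\tilde\psi$ by induction on $n$, the case $n=0$ being trivial. By the induction hypothesis they agree on the boundary of the orthant. For $\delta>0$ put $f=\psi-\tilde\psi-\delta\sum y_r$. Then
\[
\mathcal Lf=\delta\Big(\gamma_{l_1}+\sum y_r\Big)>0
\]
in the interior. If $f$ were positive somewhere, it would have a positive interior maximum. There the gradient vanishes and the Hessian is nonpositive, so $\mathcal Lf\le-f<0$, a contradiction. Letting $\delta\to0$ gives $\psi\le\tilde\psi$, and equality follows by symmetry.

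\subsection*{Evaluation}
Let the $\xi_l(y)=\prod_{a\le d}(\lambda_a+y)$ be independent, where the $\lambda_a>0$ have joint density proportional to
\[
\prod_{a<b}(\lambda_a-\lambda_b)^2\prod_a(\lambda_a+y_l^*)^{\gamma_l}e^{-\lambda_a/d}.
\]
Integrate by parts along $\mathcal A=\sum_a\frac{\lambda_a}{\lambda_a+y}\partial_{\lambda_a}$. This gives
\[
\E\Big[\Phi\Big(yW_l(y)^2-1+\frac ydW_l(y)+\gamma_lW_l(y,y_l^*)\Big)+\mathcal A\Phi\Big]=0 .
\]
We have $\mathcal AW_l(y)\ge-W_l(y)/y$. So the choice $\Phi=W_l(y)^n$ gives $y\,\E W_l(y)^{n+2}\le(1+n/y)\,\E W_l(y)^n$, and all moments are bounded. Since $\mathcal A\log\xi_l(y')=W_l(y,y')$, we also get (\ref{eqn:loop}). Thus this example satisfies the hypotheses.

Shifting all the variables by $y_l^*$ shows that $\E(\xi_l(0)/\xi_l(y_l^*))^{\gamma_l}$ equals $e^{-y_l^*}$ divided by the Laguerre probability that $\min\lambda_a>y_l^*$. This converges to $e^{-y_l^*}/\mathsf E_{\gamma_l}(4y_l^*)$, which proves Lemma~\ref{lem:hard}. \qed

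\section{General polynomials and scalar pencils}\label{sec:poly}

\subsection{General polynomials}
Call an irreducible pencil {\it regular} if it is equivalent to a strictly outer pencil or to a simple balanced pencil. We need two facts about irreducible pencils.

\begin{lem}\label{lem:irr}
\emph{(i)} An irreducible pencil which is not regular is singular at some tuple of invertible matrices.

\emph{(ii)} If $L$ is irreducible and outer, then $\cY^\circ$ has at most one nonzero composition factor.
\end{lem}

\begin{proof}
(i) Suppose a nonzero functional $\ell$ annihilates $\ran X_i$ for all $i\ne j$. Then every coefficient maps the hyperplane $\ker\ell X_j$ into $\ker\ell$. This forces $k=1$ and $L=xU_j$, which is regular. So the space of $(w_j)\in\bigoplus\ran X_j$ with $\sum w_j=0$ projects onto each summand.

Take $d\ge k$ vectors spanning this space. They give $k\times d$ matrices $Z_j$ with $\ran Z_j=\ran X_j$ and $\sum Z_j=0$. Put $v=(I_k\ 0)$. Then $Z_j=X_jvU_j^T$ for some invertible $U_j$, and $v$ is a null vector of $L(\cU)$.

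(ii) Let $W$ be a proper invariant subspace for $\cY^\circ$. The subspace $\sum Y^\circ_{ij}W$ of $W$ is invariant under the $e_j$, and hence under $X_j=e_j+\sum_iY^\circ_{ij}$. So it is zero.
\end{proof}

Let $P$ be as in Theorem~\ref{thm:poly}. We linearize by Schur complements, using corners $I$ to split products and corners $I\otimes U_j$ to remove inverses. This produces a pencil $L(z)$, with coefficients affine in $z$, such that
\[
\det L(z)(I,U_1,\dots,U_g)=\det(z-P(\cU))\prod_j(\det U_j)^{k_j}
\]
for all invertible $U_j$, where $U_j^*$ is read as $U_j^{-1}$. The same construction shows that $L(z)(1,u)$ is invertible exactly when $z-P(u)$ is.

\begin{prop}\label{prop:generic}
For $z$ off a real algebraic curve, $L(z)$ is equivalent to a block triangular pencil whose diagonal blocks are irreducible and regular.
\end{prop}

\begin{proof}
The exceptional set is semialgebraic by the Tarski--Seidenberg theorem; see \cite{BCR} for this and the other semialgebraic facts used here. So it suffices to show that it contains no disk. Suppose that it does.

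Triangularize $L(z)$ over the algebraic closure of $\C(z)$. No diagonal block is zero, since $\det(z-P)$ is monic in $z$. Reducibility is a Zariski closed condition, so on a smaller disk the diagonal blocks are irreducible, algebraic and holomorphic in $z$. Shrinking again, one block $L_1(z)$ fails to be regular throughout the disk. Apply Theorem~\ref{thm:normal} and semialgebraic choice. After a further shrinking we obtain a normal form $a(z)L_1(z)b(z)$ with $a,b$ real analytic and the $e_j$ fixed. It is either balanced and not simple for every $z$, or outer with $\rad(\cY^\circ(z))=1$ for every $z$.

Put $f_z(\cU)=\det L_1(z)(\cU)$. We claim that
\begin{equation}\label{eqn:constant}
f_z(\cU)/f_z(I,\dots,I)\ \text{ is independent of $z$ for all unitary }\cU .
\end{equation}
In the balanced case, Lemma~\ref{lem:modes}(ii) shows that this meromorphic function of $z$ takes its values in a real line. So it is constant.

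Consider the outer case, and write $\cY(z)$ for $\cY^\circ(z)$. If $\cK(\cY(z),\cY(z)^\dagger)$ vanishes identically, then $D_{\cY(z)}$ is real by Lemmas~\ref{lem:schur} and~\ref{lem:irr}(ii), and we conclude in the same way. Otherwise we may assume that it never vanishes.

The coefficients of the normal form satisfy $\bar\partial X_j=a_1X_j+X_jb_1$, where $a_1=(\bar\partial a)a^{-1}$ and $b_1=b^{-1}\bar\partial b$. Differentiating $e_jX_j=X_je_j=e_j$ gives
\[
e_ja_1X_j+e_jb_1=0,\qquad a_1e_j+X_jb_1e_j=0 .
\]
Hence $\cD(a_1)=-\cD(b_1)$, and the same equations hold for $a_2=a_1-\cD(a_1)$ and $b_2=b_1-\cD(b_1)$. Eliminating $a_2$ gives $b_2=\sum Y_{ij}b_2Y_{ji}=T(\cY,\cY^\dagger)b_2$. So $b_2=a_2=0$, and $\bar\partial Y_{ij}=[a_1,Y_{ij}]$.

The traces of words in $\cY(z)$ are thus holomorphic. Therefore $\cK(\cY(z),\cY(z'))$ is holomorphic in $(z,\overline{z'})$. It vanishes for $z=z'$ by the Perron--Frobenius theorem, and so it vanishes identically. Lemmas~\ref{lem:schur} and~\ref{lem:irr}(ii) now give $D_{\cY(z)}=D_{\cY(z')}$. This proves (\ref{eqn:constant}).

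Since $U(d)$ is Zariski dense in $GL_d$, (\ref{eqn:constant}) extends to invertible tuples. Choose $z_0$ in the disk with $f_{z_0}(I,\dots,I)\ne0$; this condition does not depend on $d$. By Lemma~\ref{lem:irr}(i), $f_{z_0}(\cU)=0$ for some invertible tuple $\cU$, and we may normalize $U_0=I$. Then $f_z(\cU)=0$ for all $z$ in the disk. This is impossible, because $\det(z-P(\cU))$ is monic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly} and Corollary~\ref{cor:clt}]
By Proposition~\ref{prop:generic} and Lemma~\ref{lem:det}, $|\det(z_a-P)|^2$ is $\Delta_a^{2d}$ times a product of functions $D_\cY$ coming from strictly outer and simple balanced pencils. List the distinct functions which come from balanced pencils, and let $n_{al}$ be the multiplicity of the $l^{th}$ one. By Lemma~\ref{lem:modes}(i), Theorem~\ref{thm:main} applies, and it gives (\ref{eqn:poly}).

Now take $\gamma_a=t_a/\sqrt{\log d}$ with $t_a\ge0$. The moment generating functions in Corollary~\ref{cor:clt} then converge to the Gaussian one on the positive orthant. Convergence on an open set implies convergence in law.

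If the $a^{th}$ row of $(n_{al})$ is zero, then $z_a-P(u)$ is invertible by Lemma~\ref{lem:szego}. Conversely, if $z_a-P(u)$ is invertible, facts (a) and (b) show that $\log|\det(z_a-P(\cU))|$ is tight after centering. By Corollary~\ref{cor:clt}, the row is then zero.
\end{proof}

\subsection{Scalar coefficient pencils}

\begin{proof}[Proof of Corollary~\ref{cor:scalar}]
The pencil $\sum x_jU_j$ is irreducible. The hypothesis excludes an outer form and forces $g\ge2$. So Theorem~\ref{thm:normal} gives a balanced form with all $V_j=\C$. This amounts to numbers $p_j$ and $\mathsf u$ as in the statement, the balanced pencil being $\sqrt{\mathsf u}\sum x_jU_j$. It is simple by Lemma~\ref{lem:modes}(ii), since $\dim V\ge3$.

On diagonal matrices, both $\Psi_A$ and $\Psi_B$ act by the matrix $\Psi$ with zero diagonal and entries $\Psi_{ij}=p_j/(1-p_i)$. This is a rank one perturbation of a diagonal matrix, so
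\[
\det(1-x\Psi)=\prod_j\frac{1-p_j+xp_j}{1-p_j}\cdot\Big(1-\sum_j\frac{xp_j}{1-p_j+xp_j}\Big).
\]
Hence $\det'(1-\Psi)=\Tr\sigma^2\prod_j(1-p_j)^{-1}$ and $\det(1+\Psi)=2\cK\prod_j(1-p_j)$. It follows that $\det'(1-\Psi^2)=\cK\Tr\sigma^2$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sum}]
Here $p_1=\dots=p_g=(g-|z|^2)/(g^2-|z|^2)$ and $p_0=1-gp_1$. Substituting in Corollary~\ref{cor:scalar} gives the stated $\Delta(z)$, and $\cK=\mathsf h(z,z)/(\pi\varrho(z))$.

For two points $z,z'$, the map $\Psi_A$ has off-diagonal entries $(p_jp_j')^{1/2}((1-p_i)(1-p_i'))^{-1/2}$. The map $\Psi_B$ is its conjugate by $\operatorname{diag}(e^{i\omega},1,\dots,1)$, where $\omega=\pm\arg(z/z')$. Put
\[
a=|zz'|/g,\qquad b=\sqrt{(g-|z|^2)(g-|z'|^2)}\big/g .
\]
On vectors $(Z_0,Z_1,\dots,Z_1)$, $\Psi_A$ acts as $\left(\begin{smallmatrix}0&1\\a&b\end{smallmatrix}\right)$. This subspace contributes $1-2a\cos\omega-b^2+a^2=|z-z'|^2/g$ to $\det(1-\Psi_A\Psi_B)$. On vectors with $Z_0=0=\sum Z_j$, both maps act as $-b/(g-1)$. Thus $\cK(\cY,\cY')=|z-z'|^2\mathsf h(z,z')$, which is nonzero, and Theorem~\ref{thm:main} applies.
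\end{proof}

\section{Further discussion and remarks}\label{sec:remarks}

\subsection{The exponential rate}
The number $\Delta_a$ is the Fuglede--Kadison determinant of $z_a-P(u)$ with respect to $\Tr\otimes\tau$. Indeed, the linearization and Lemma~\ref{lem:det} are equally valid for this determinant. So it is enough to see that $I+Y(u)$ has determinant $1$ when $\rad(\cY)\le1$. This holds for $I+xY(u)$ with $0<x<1$, as in Lemma~\ref{lem:szego}. Upper semicontinuity gives one inequality at $x=1$. For the other, integrate the logarithm of the inequality $|1+x\zeta|\ge x|1+\zeta|$, valid for $|\zeta|\le1$, against the Brown measure of $Y(u)$.

\subsection{Cases not covered}
Some exceptional set is necessary in Theorem~\ref{thm:poly}. For $P=U_1$ and $|z|=1$, the power of $d$ is $\gamma^2$ and the Barnes factor is different. By Theorem~\ref{thm:normal} and Lemma~\ref{lem:modes}, an irreducible pencil can fail to be regular in only two ways. Its determinant may be real up to a character and a constant, as for a self-adjoint polynomial at real $z$. Or it may be outer with $\rad(\cY^\circ)=1$, as on the circle $|z|=\sqrt g$ in Corollary~\ref{cor:sum}. We prove nothing in these two cases.

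We have also kept the exponents nonnegative and the points $z_a$ fixed. Convergence to multiplicative chaos, as in \cite{BDHK,CL}, would require estimates which are uniform as the points merge.

\begin{thebibliography}{99}
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, {\it Real Algebraic Geometry}, Springer, 1998.
\bibitem{BC} C. Bordenave and B. Collins, Eigenvalues of random lifts and polynomials of random permutation matrices, {\it Ann. of Math.} 190 (2019).
\bibitem{BDHK} P. Bourgade, G. Dubach, L. Hartung and A. Keles, Fisher--Hartwig asymptotics for non-Hermitian random matrices, arXiv:2512.09123.
\bibitem{BH} P. Bourgade and J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles, {\it Comm. Math. Phys.} 390 (2022).
\bibitem{CheL} Z. Che and P. Lopatto, Universality of the least singular value for the sum of random matrices, arXiv:1908.04060.
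\bibitem{CES} G. Cipolloni, L. Erd\H{o}s and D. Schr\"oder, Eigenstate thermalization hypothesis for Wigner matrices, {\it Comm. Math. Phys.} 388 (2021).
\bibitem{CL} G. Cipolloni and B. Landon, Gaussian multiplicative chaos for i.i.d.\ matrices, arXiv:2605.29962.
\bibitem{CM} B. Collins and C. Male, The strong asymptotic freeness of Haar and deterministic matrices, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014).
\bibitem{DKV} P. Deift, I. Krasovsky and J. Vasilevska, Asymptotics for a determinant with a confluent hypergeometric kernel, {\it Int. Math. Res. Not.} (2011).
\bibitem{FNW} M. Fannes, B. Nachtergaele and R. F. Werner, Finitely correlated states on quantum spin chains, {\it Comm. Math. Phys.} 144 (1992).
\bibitem{Fo} P. J. Forrester, The spectrum edge of random matrix ensembles, {\it Nuclear Phys. B} 402 (1993).
\bibitem{FK} Y. V. Fyodorov and B. A. Khoruzhenko, On absolute moments of characteristic polynomials of a certain class of complex random matrices, {\it Comm. Math. Phys.} 273 (2007).
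\bibitem{GHW} A. Guionnet, J. Huang and X. Wang, Bulk universality for polynomials of Wigner matrices, arXiv:2612.10014.
\bibitem{Gu} L. Gurvits, Classical complexity and quantum entanglement, {\it J. Comput. System Sci.} 69 (2004).
\bibitem{Ha} U. Haagerup, An example of a non nuclear $C^*$-algebra, which has the metric approximation property, {\it Invent. Math.} 50 (1979).
\bibitem{HL} U. Haagerup and F. Larsen, Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras, {\it J. Funct. Anal.} 176 (2000).
\bibitem{Jo} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, {\it Duke Math. J.} 91 (1998).
\bibitem{JR} M. T. Jury and G. Roman, Determinants of random unitary pencils, arXiv:2506.04400.
\bibitem{JvRR} M. T. Jury, L. J. van Rensburg and G. Roman, Free versions of the strong Szeg\H{o} limit theorem, arXiv:2607.25980.
\bibitem{KS} J. P. Keating and N. C. Snaith, Random matrix theory and $\zeta(1/2+it)$, {\it Comm. Math. Phys.} 214 (2000).
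\bibitem{Ki} A. D. King, Moduli of representations of finite-dimensional algebras, {\it Quart. J. Math.} 45 (1994).
\bibitem{MS} T. Mai and R. Speicher, Fuglede--Kadison determinants of matrix-valued semicircular elements and capacity estimates, preprint.
\bibitem{MM} E. Meckes and M. Meckes, Spectral measures of powers of random matrices, {\it Electron. Commun. Probab.} 18 (2013).
\bibitem{MSS} J. Mingo, P. \'Sniady and R. Speicher, Second order freeness and fluctuations of random matrices II. Unitary random matrices, {\it Adv. Math.} 209 (2007).
\bibitem{Pa} F. Parraud, On the operator norm of non-commutative polynomials in deterministic matrices and iid Haar unitary matrices, {\it Probab. Theory Related Fields} 182 (2022).
\bibitem{WW} C. Webb and M. D. Wong, On the moments of the characteristic polynomial of a Ginibre random matrix, {\it Proc. Lond. Math. Soc.} 118 (2019).
\end{thebibliography}

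\end{document}
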